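\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\lra}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Conf}{Conf}
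\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Natural operations and $2$-primary exponents]
{Natural operations on looped spheres and the Barratt--Mahowald
exponent conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Localise at the prime $2$. Barratt and Mahowald conjectured that the
torsion in $\pi_*(S^{2n+1})$ has exponent $2^n$ or $2^{n+1}$; the best
known bound, due to Selick, is $2^{\lceil 3n/2\rceil}$. We obtain the
conjectured rate of growth in an exponentially long range: for every
$\epsilon>0$ there is an $\eta>0$ such that, for large $n$, the group
$\pi_t(S^{2n+1})$ has exponent at most $2^{(1+\epsilon)n}$ whenever
$2n+1<t\le 2^{\eta n}$. For all $t>2n+1$ the same bound holds for the
image of this group in the Goodwillie approximations of degree at most
$2^{\eta n}$, and there the rate $2^n$ is optimal. The proof factors a
power map through the iterated suspension, using a spectrum of natural
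operations on looped spheres.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the order of the $2$-torsion in the homotopy groups
of spheres, and the factorisations of power maps through suspension maps
by which that order is controlled.

At an odd prime $p$, Cohen, Moore and Neisendorfer \cite{CMN,Nei}
factored the $p$-power map on $\Omega^2S^{2n+1}$ through the double
suspension and deduced that $p^n$ annihilates the $p$-torsion in
$\pi_*(S^{2n+1})$. A factorisation of the same kind describes the first
differential of the $EHP$ spectral sequence. Grbi\'c \cite{Gr}
approached it by showing that certain maps out of an approximation to
$\Omega^2S^{2n+1}$ are determined on a three-cell complex, and Richter
\cite{Ri} established it on all of $\Omega^2S^{2np+1}$.

At the prime $2$ the exponent is unknown. James \cite{Ja} showed that
$4^n$ annihilates the $2$-torsion in $\pi_*(S^{2n+1})$, and in 1984
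Selick \cite{Se} lowered this to $2^{\lceil 3n/2\rceil}$. Barratt and
Mahowald conjectured (see \cite{Co}) that the exponent is $2^n$ for
$n\equiv0,3\pmod 4$ and $2^{n+1}$ otherwise. This number is the stable
order of $\R P^{2n}$ \cite{To}. In terms of the $EHP$ spectral sequence,
multiplication by $2$ should lower the sphere of origin by two on
average, while Selick's theorem gives $4/3$. The odd primary argument
cannot be copied, because the mod~$2$ Moore spectrum has order $4$. We
therefore treat a large number of suspensions at once. As in \cite{Gr},
the task is to single out a class of maps from a looped sphere which can
be controlled on small complexes. Here the class is defined by
naturality in the sphere rather than by multiplicativity.

From now on all spaces, spectra and homotopy groups are localised at
$2$. Our main result is the following.

\begin{thmA}
For each integer $b\ge1$ there is a function $\gamma_b(n)=o(n)$ such
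that, for all $n\ge1$ and $t>2n+1$, the exponent of $\pi_t(S^{2n+1})$ is
at most
\[
2^{(1+2^{-b-1})n+\gamma_b(n)}\cdot t^{\,b}.
\]
In particular, for every $\epsilon>0$ there is an $\eta>0$ such that,
for all large $n$, the exponent is at most $2^{(1+\epsilon)n}$ whenever
$2n+1<t\le2^{\eta n}$.
\end{thmA}

The case $b=1$ already improves on Selick's bound for
$t\le 2^{(1/4-\epsilon)n}$ and $n$ large. There is also a statement in
all degrees. Let $P_q$ be the $q$-th Goodwillie approximation of the
identity functor on pointed spaces.

\begin{thmB}
For every $\epsilon>0$ there is a constant $C$ such that, for all
$n,q\ge1$ and $t>2n+1$, the image of
$\pi_t(S^{2n+1})\lra\pi_t(P_qS^{2n+1})$ has exponent at most
$C\cdot2^{(1+\epsilon)n}\cdot q^{\,C}$.
\end{thmB}

The stabilisation map factors through every $P_qS^{2n+1}$, and the image
of $J$ contains elements of order $2^{n-O(1)}$ which desuspend to
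$S^{2n+1}$ \cite{Mah}. So when $\log q=o(n)$, the largest order of a
torsion element in the image of $\pi_*(S^{2n+1})$ in
$\pi_*(P_qS^{2n+1})$ is $2^{n+o(n)}$. For $q=1$ this is a classical
consequence of the Kahn--Priddy theorem \cite{KP}.

Both theorems come from a factorisation of a power map through the
$k$-fold suspension $E^k$.

\begin{thmC}
There is a nondecreasing function $\delta\colon\mathbb N\lra\mathbb N$,
with $\delta(k)=o(k)$, having the following property. Let $m\ge1$ be
odd, let $k\ge2$ be even, let $q=2^J\ge2$, and put
\[
a=k/2+J+\delta(k).
\]
If $r>qk$, then the $2^a$-power map on $\Omega^{r+k}P_qS^{m+k}$ factors
up to homotopy through
$\Omega^rE^k\colon\Omega^rP_qS^m\lra\Omega^{r+k}P_qS^{m+k}$.
\end{thmC}

\begin{corD}
Let $m$ be odd and $k$ even, with $2\le k<m\le u$. Then the cokernel of
$E^k\colon\pi_u(S^m)\lra\pi_{u+k}(S^{m+k})$ has exponent at most
$2^{k/2+\delta(k)}\cdot u/(m-1)$.
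\end{corD}

These results do not prove the Barratt--Mahowald conjecture. Apart from
the error term in $n$, the bound of Theorem~A grows with $t$, and for
very large $t$ Selick's bound is better. What they show is that elements
of order greater than $2^{(1+\epsilon)n}$ can occur only in degrees, and
in Goodwillie filtrations, which are exponentially large in $n$.

Several ingredients of the proof come from earlier work. Arone and
Mahowald \cite{AM} used vanishing lines for the layers of the Goodwillie
tower to study the periodic homotopy of spheres. Burklund \cite{Bu} used
the vanishing curve of the Adams--Novikov spectral sequence to bound the
exponent of the $s$-th stable stem by $2^{o(s)}$. The Goodwillie tower
is applied to bound the size and exponent of unstable groups by Burklund
and Senger in an appendix to \cite{Bu}, and to bound their size by Boyde
\cite{Bo}. Nervo \cite{Ner} has proposed an approach to the odd primary
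exponent theorem through the spaces $P_qS^m$. As far as we know, none of
this work improves on Selick's bound in a range of degrees which is
exponential in $n$.

\begin{notation}
Homology has coefficients in $\F$. The Steenrod algebra is $\A$, and
$\A(j)$ is the subalgebra generated by $Sq^1,\dots,Sq^{2^j}$. We write
$\Ext_B(V)$ for $\Ext_B(V,\F)$. A spectrum is \emph{$c$-connective} if
its homotopy vanishes below degree $c$. The sphere spectrum is
$\mathbb S$, mapping spectra are written $\map$, and $K^\vee$ is the
dual of a finite spectrum $K$. Limits, colimits and natural
transformations are meant in the homotopy coherent sense.
\end{notation}

\section{Natural operations on looped spheres}

\subsection{Preliminary definitions and known results}
\label{prelim}

We collect the published results that will be used.

\medskip\noindent{\it 1. The tower of the identity.}
For $q\ge2$ there is a natural fibration sequence
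\[
P_qX\lra P_{q-1}X\lra\Omega^\infty\Sigma\bD_qX,\qquad
\bD_qX=(\partial_q\wedge X^{\wedge q})_{h\Sigma_q},
\]
where $\partial_q$ is a finite wedge of $(1-q)$-spheres and
$P_1=\Omega^\infty\Sigma^\infty$. For $m\ge2$ the map $S^m\lra P_qS^m$
is $((q+1)(m-1)+1)$-connected \cite{Go,Jo}.

Let $m$ be odd. Arone and Mahowald \cite{AM} proved that $\bD_qS^m$ is
contractible unless $q$ is a power of $2$, and that for $q=2^j\ge2$ it
has finite homotopy groups and its cohomology is free over $\A(j-1)$.
The suspension $\bD_qS^m\lra\Sigma^{-2}\bD_qS^{m+2}$ is onto in homology
(\cite{AM}, \cite[Chapter 2]{Be1}). Behrens \cite{Be2} and Kuhn
\cite{Ku} proved that the $E^2$-term of the homotopy spectral sequence
of the tower $\{P_{2^j}S^1\}$ consists of $\pi_1(P_1S^1)$ alone.

\medskip\noindent{\it 2. The tower of $\Sigma^\infty\Omega^l$.}
For a spectrum $Z$ put
$D_{l,i}(Z)=(\Conf_i(\R^l)_+\wedge Z^{\wedge i})_{h\Sigma_i}$. The
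configuration space $\Conf_i(\R^l)$ is equivalent to a finite free
$\Sigma_i$-complex. The $i$-th layer of the Goodwillie tower of
$Y\mapsto\Sigma^\infty\Omega^lY$ is $D_{l,i}(\Sigma^{-l}Y)$, and for
$y>l$ the fibre of the map from $\Sigma^\infty\Omega^lS^y$ to the $q$-th
stage is $(q+1)(y-l)$-connective \cite{Ar}. We write $P_q\bF$ for the
$q$-th stage of the tower of a functor $\bF$.

\medskip\noindent{\it 3. Orthogonal calculus.}
Let $\V$ be the topological category of finite dimensional real inner
product spaces and isometric embeddings. For functors on $\V$ we write
$\Nat$ for the space of natural transformations when the values are
pointed spaces, and $\nat$ for the spectrum of natural transformations
when the values are spectra. Put $dU=\R^d\otimes U$, and let $S^{dU}$
also denote the functor $U\mapsto\Sigma^\infty S^{dU}$. The following
facts are due to Weiss \cite{We}.
\begin{enumerate}
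\item[(a)] We have $\nat(S^{dU},\bG)\simeq\bG^{(d)}(0)$, where
$\bG^{(0)}=\bG$ and $\bG^{(d+1)}(U)$ is the fibre of a natural map
$\bG^{(d)}(U)\lra\Sigma^{-d}\bG^{(d)}(\R\oplus U)$. Hence
$\nat(S^{dU},-)$ preserves colimits, and takes a functor with rationally
trivial values to a rationally trivial spectrum.
\item[(b)] For $d\le e$ the map
$\Sigma^\infty\V(\R^d,\R^e)_+\lra\nat(S^{dU},S^{eU})$ which sends $g$ to
$g\otimes 1_U$ is an equivalence.
\item[(c)] Let $\bG(U)=(\Theta\wedge S^{eU})_{hO(e)}$ for a spectrum
$\Theta$ with $O(e)$-action. If there is a constant $c$ such that
$\bF(U)$ is $((e+1)\dim U-c)$-connective for all $U$, then
$\nat(\bF,\bG)\simeq *$.
\end{enumerate}
Here (a) is the description of derivatives in \cite[\S2]{We}, and (b) is
the calculation of the derivatives of a homogeneous functor in
\cite[Example 5.7]{We}, with $\Theta=\Sigma^\infty O(e)_+$. In (c), the
functor $\bG$ is polynomial of degree at most $e$, while the $e$-th
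polynomial approximation of $\bF$ is trivial by the connectivity
estimate in the erratum to \cite{We}. Weiss treats functors with values
in spaces; the statements above follow on applying
$\Omega^\infty\Sigma^i$ for all $i$.

\medskip\noindent{\it 4. Two nilpotence theorems.}
There is a nondecreasing function $f(d)=o(d)$ such that, if $Y$ is any
$0$-connective spectrum and $i\le d$, every element of $\pi_i(Y)$ of
$MU$-Adams filtration at least $f(d)$ is zero. This is the form of the
nilpotence theorem of \cite{DHS} found by Hopkins and Smith; see
\cite[Proposition 3.28 and Theorem 3.30]{Mat}.

If $B$ is a finite sub-Hopf algebra of $\A$, if $\xi_i^{2^l}$ is
primitive in the dual $B_*$, and if $l\ge i$, then its class
$h_{i,l}\in\Ext^1_B(\F)$ is nilpotent (\cite{Li,Wi}; see also
\cite[Appendix B]{Pa}).

\subsection{The strategy for the proof of Theorem C}

For the rest of Section~2 fix an odd $m\ge1$ and an even $k\ge2$. Let
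$W_q(X)$ be the fibre of $E^k\colon P_qX\lra\Omega^kP_q\Sigma^kX$, and
let $\bW_q(X)$ be the fibre of $\bD_qX\lra\Sigma^{-k}\bD_q\Sigma^kX$.
Then $W_1\simeq*$, and there are natural fibration sequences
\begin{equation}
\label{tower}
W_q\lra W_{q-1}\lra\Omega^\infty\Sigma\bW_q.
\end{equation}
If $\overline\rho$ is the reduced permutation representation of
$\Sigma_q$, then
\begin{equation}
\label{layer}
\bW_q(X)\simeq
(\partial_q\wedge S(k\overline\rho)_+\wedge X^{\wedge q})_{h\Sigma_q}.
\end{equation}
On odd spheres $\bW_q$ is trivial unless $q$ is a power of $2$.

\begin{lemma}
\label{free}
Let $q=2^j\ge2$ and let $y$ be odd. Then $\bW_q(S^y)$ is
$(q(y-1)+1)$-connective, its homotopy groups are finite, and its
cohomology is free over $\A(j-1)$.
\end{lemma}

\begin{proof}
The connectivity is read off from \eqref{layer}, and finiteness is
inherited from $\bD_q$. Since suspension is onto in homology, there is a
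short exact sequence
\[
0\lra H^*(\Sigma^{-k}\bD_qS^{y+k})\lra H^*(\bD_qS^y)\lra
H^*(\bW_qS^y)\lra0.
\]
The first two terms are free over $\A(j-1)$. Free modules over this
finite Hopf algebra are injective, so the sequence splits over
$\A(j-1)$ and the third term is free.
\end{proof}

Put $L(X)=\Omega^{k+1}\Sigma^kX$ and $L_q(X)=\Omega^{k+1}P_q\Sigma^kX$,
and consider the composite
\[
\nu\colon L\lra L_q\stackrel{\partial}{\lra}W_q,
\]
where $\partial$ is the connecting map. Theorem~C is a bound on the
order of $\partial$ after looping, and we prove it in three steps.

First we place $\nu$ in $\pi_0$ of a spectrum $\T(W_q)$ of natural
operations, which is filtered by spectra $M_1,\dots,M_J$. Next we show
that $M_j$ has $\A(j-1)$-free cohomology and is
$-(2^j-1)k$-connective. It is naturality which provides this lower
bound. We also find how many loops are needed to realise a relation in
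$\pi_0\T(W_q)$. Finally we compare Adams filtrations. The class $2^a\nu$
has filtration at least $a$. Up to lower order terms, the filtration in
$\pi_0(M_j)$ is bounded by
\[
\frac{(2^j-1)k}{|v_j|}=\frac k2
\]
for every $j$. The point is that this amount is needed only once, and
not once for each layer.

\subsection{The construction of a spectrum of operations}

Let $F$ be a homotopy functor from pointed spaces to pointed spaces or
spectra. For $N=2,4,8,\dots$ define a functor on $\V$ by
\[
F^{[N]}(U)=F(S^m\wedge S^{NU}).
\]
Only the values of $F$ on odd spheres occur here. Precomposition with
the doubling functor $U\mapsto\R^2\otimes U$ turns $F^{[N]}$ into
$F^{[2N]}$, so we may define
\[
\N(F,G)=\colim_N\Nat(F^{[N]},G^{[N]}),\qquad
\n(\bF,\bG)=\colim_N\nat(\bF^{[N]},\bG^{[N]}).
\]
Both preserve finite limits in the second variable, and
$\N(F,\Omega^\infty\bG)\simeq\Omega^\infty\n(\Sigma^\infty F,\bG)$.
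Setting $U=0$ gives evaluation maps
\[
\N(F,G)\lra\mathrm{Map}_*(F(S^m),G(S^m)),\qquad
\n(\bF,\bG)\lra\map(\bF(S^m),\bG(S^m)).
\]
The colimit over $N$ serves to remove the Stiefel manifolds which appear
in fact~(b).

\begin{pro}
\label{evaluate}
Let $\bF(X)=\Sigma^\infty\Omega^l\Sigma^kX$ with $l\ge1$, and let
$q=2^j\ge2$. Then both maps in
\[
\n(\bF,\bW_q)\longleftarrow\n(P_q\bF,\bW_q)\lra
\map\bigl((P_q\bF)(S^m),\bW_q(S^m)\bigr)
\]
are equivalences.
\end{pro}

\begin{proof}
Inducing along $\Sigma_q\subset O(qN)$ in \eqref{layer} puts
$\bW_q^{[N]}$ in the form required in (c), with $e=qN$. The fibre of
$\bF^{[N]}(U)\lra(P_q\bF)^{[N]}(U)$ is $((q+1)N\dim U-c)$-connective for
some $c$. Indeed, this is the convergence estimate for
$\Sigma^\infty\Omega^l$ when $\dim U$ is large, and in the finitely many
other dimensions the fibre is bounded below. As $(q+1)N\ge qN+1$, the
left map is an equivalence by (c).

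For the right map, consider first the functors
$X\mapsto\Sigma^\infty X^{\wedge i}$ and
$X\mapsto\Sigma^\infty X^{\wedge q}$, where $1\le i\le q$. By (b),
evaluation for this pair is the $(q-i)m$-fold suspension of the
augmentation
\begin{equation}
\label{stiefel}
\colim_N\Sigma^\infty\V(\R^{iN},\R^{qN})_+\lra\mathbb S,
\end{equation}
where the colimit is taken along $g\mapsto g\otimes1_{\R^2}$. If $i<q$,
the connectivity of the Stiefel manifolds tends to infinity, so
\eqref{stiefel} is an equivalence. If $i=q$, the manifolds are the
groups $O(qN)$, and in the stable range the maps between them induce
multiplication by $2$ on homotopy groups. Their colimit is a connected
$H$-space with uniquely $2$-divisible homotopy groups, so it has the
mod~$2$ homology of a point. In both cases \eqref{stiefel} becomes an
equivalence after smashing with the mod~$2$ Moore spectrum.

The functor $P_q\bF$ is built from the functors
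$\Sigma^\infty X^{\wedge i}$, $i\le q$, by finitely many shifts and
cofibre sequences. By (a), $\n(P_q\bF,-)$ therefore preserves colimits,
and so does $\map((P_q\bF)(S^m),-)$. By \eqref{layer}, $\bW_q$ is built
from $\Sigma^\infty X^{\wedge q}$ by shifts and colimits. Hence the
right map in the Proposition is a mod~$2$ equivalence. Its source and
target are $2$-local, and they are rationally trivial by (a) and
Lemma~\ref{free}. So it is an equivalence.
\end{proof}

We now make looping invertible. Take the $\infty$-category of functors
from $\V$ to pointed spaces, form its sequential colimit along
precomposition with the doubling functor, and then form the sequential
colimit of the result along $\Omega$. All the functors involved preserve
finite limits. The outcome is a stable $\infty$-category, since the
second step is the Spanier--Whitehead construction applied to the
opposite category \cite[\S C.1.1]{Lu2}.

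\begin{defn}
For a space valued functor $G$, let $\T(G)$ be the mapping spectrum from
$L^{[2]}$ to $G^{[2]}$ in this stable $\infty$-category.
\end{defn}

By construction $\T$ takes fibration sequences to fibre sequences of
spectra, and
\begin{equation}
\label{zeroth}
\Omega^\infty\T(G)\simeq\colim_r\N(\Omega^rL,\Omega^rG)
\simeq\colim_r\N(\Sigma^r\Omega^rL,G).
\end{equation}
The last colimit is taken along the counit maps
$\Sigma^{r+1}\Omega^{r+1}L\lra\Sigma^r\Omega^rL$. It follows that
\begin{equation}
\label{stable}
\T(\Omega^\infty\bG)\simeq
\colim_r\n(\Sigma^\infty\Sigma^r\Omega^rL,\bG),
\end{equation}
because the two sides are exact functors of $\bG$ which agree after
applying $\Omega^\infty$ \cite[Corollary 1.4.2.23]{Lu1}.

\subsection{The layers of $\T(W_q)$}

Put $M_j=\T(\Omega^\infty\bW_{2^j})$. From \eqref{tower} we obtain
$\T(W_1)\simeq*$ and fibre sequences
\begin{equation}
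\label{Ttower}
M_j\lra\T(W_{2^j})\lra\T(W_{2^{j-1}}),\qquad j\ge1.
\end{equation}
Fix $q=2^j$, and let $K_r$ be the finite spectrum
$(P_q\Sigma^\infty\Sigma^r\Omega^rL)(S^m)$.
Proposition~\ref{evaluate} and \eqref{stable} give
\begin{equation}
\label{Mj}
\n(\Sigma^\infty\Sigma^r\Omega^rL,\bW_q)\simeq K_r^\vee\wedge\bW_q(S^m),
\qquad M_j\simeq\colim_rK_r^\vee\wedge\bW_q(S^m).
\end{equation}

\begin{lemma}
\label{dimension}
The homology of $K_r$ vanishes above degree $q(m+k-1)-k$. The homology
of the cofibre of $K_{r+1}\lra K_r$ vanishes above degree
$q(m+k-1)-2k-r+1$.
\end{lemma}

\begin{proof}
Put $l=k+r+1$ and $x=m-r-1$. The spectrum $K_r$ has a finite filtration
with layers $\Sigma^rD_{l,i}(S^x)$ for $1\le i\le q$. On the $i$-th
layer, $K_{r+1}\lra K_r$ is the $r$-fold suspension of a map
\[
\sigma\colon\Sigma D_{l+1,i}(S^{x-1})\lra D_{l,i}(S^x).
\]
As $\sigma$ comes from a map of homogeneous functors, it is induced by a
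$\Sigma_i$-map of coefficient spectra. By the Thom isomorphism,
increasing $x$ by one, with $l$ fixed, just shifts $\sigma_*$ by $i$
degrees. We may therefore compute with $x$ large. Then $\sigma_*$ is the
weight $i$ part of the homology suspension from $\Omega^{l+1}S^{x+l}$ to
$\Omega^lS^{x+l}$.

Recall from \cite{CLM} that $H_*(\Omega^lS^{x+l})$ is polynomial on the
classes
\[
Q_{u_1}\cdots Q_{u_s}\iota,\qquad s\ge0,\quad
1\le u_1\le\dots\le u_s\le l-1.
\]
Such a class has weight $2^s$ and degree at most $2^sx+(2^s-1)(l-1)$.
Thus a monomial of weight $i$ with $e$ factors has degree at most
$ix+(i-e)(l-1)$. The first assertion follows from
\[
r+ix+(i-1)(l-1)=i(m+k-1)-k.
\]

By the same estimate, neither the source nor the target of $\sigma_*$
contains a decomposable monomial above degree $ix+(i-2)(l-1)$. The map
$\sigma_*$ sends $Q_{u_1}\cdots Q_{u_s}\iota$ to
$Q_{u_1-1}\cdots Q_{u_s-1}\iota$, where $Q_0$ is the squaring map. So it
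sends the generators to distinct monomials, and it hits every generator.
Hence it is bijective above that degree. The second assertion follows
from $r+ix+(i-2)(l-1)=i(m+k-1)-2k-r$.
\end{proof}

\begin{pro}
\label{layers}
\begin{enumerate}
\item[(i)] The spectrum $M_j$ is $-(2^j-1)k$-connective, its homotopy
groups are finite, and its cohomology is free over $\A(j-1)$.
\item[(ii)] If $q=2^J$ and $r\ge qk$, then
$\pi_0\N(\Omega^rL,\Omega^rW_q)\lra\pi_0\T(W_q)$ is an isomorphism.
\end{enumerate}
\end{pro}

\begin{proof}
By Lemma~\ref{dimension}, the spectrum $\colim_rK_r^\vee$ is of finite
type and is $(k-2^j(m+k-1))$-connective. Part (i) follows from
\eqref{Mj} and Lemma~\ref{free}, since the tensor product of a free
$\A(j-1)$-module with any module is free.

The same two lemmas show that the fibre of
\[
K_r^\vee\wedge\bW_{2^j}(S^m)\lra K_{r+1}^\vee\wedge\bW_{2^j}(S^m)
\]
is $(r-(2^j-2)k)$-connective. For $j\le J$ and $r\ge qk$ this number is
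at least $2k\ge4$. Therefore the map
\[
\N(\Omega^rL,\Omega^rG)\lra\Omega^\infty\T(G)
\]
of \eqref{zeroth} is $5$-connected for
$G=\Omega^\infty\Sigma\bW_{2^j}$. By induction on $j$, using
\eqref{tower}, it is $4$-connected for $G=W_{2^j}$, $j\le J$. This
proves (ii).
\end{proof}

\subsection{A vanishing line which is uniform in the layer}

We need a version of the vanishing theorem of Anderson and Davis
\cite{AD} in which the intercept does not depend on $j$. The proof
follows the method of Miller and Wilkerson \cite{MW}.

\begin{lemma}
\label{line}
For every $\epsilon>0$ there are integers $j_0\ge1$ and $c\ge0$, with
$2^{-j_0}\le\epsilon$, having the following property. If $j\ge j_0$ and
$V$ is an $\A$-module, concentrated in nonnegative degrees and free over
$\A(j-1)$, then
\[
\Ext_\A^{s,t}(V)=0\qquad\text{for}\quad t<(2-\epsilon)2^j(s-c).
\]
\end{lemma}

\begin{proof}
We may assume $\epsilon<1$. Choose $i_0\ge1$ with
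$2^{-i_0}\le\epsilon$ and put $j_0=2i_0$. For $j\ge j_0$ put
$d=2^{j+1}-2^{j-i_0}$, so that $d\ge(2-\epsilon)2^j$.

For $1\le i\le v+2$ let $B(v,i)$ be the sub-Hopf algebra of $\A$ dual to
$\F[\xi_1,\xi_2,\dots]/(\xi_u^{2^{e(u)}})$, where
\[
e(u)=\begin{cases}\max(v+1-u,0)&\text{if }u<i,\\
\max(v+2-u,0)&\text{if }u\ge i.\end{cases}
\]
The ideal is a Hopf ideal because $e(u)+u$ is nondecreasing. We have
$B(v,v+2)=\A(v-1)$ and $B(v,1)=\A(v)$. So the algebras $B(v,i)$ with
$v\ge j$ form a chain which starts at $\A(j-1)$ and exhausts $\A$.

A step $B'=B(v,i+1)\subset B=B(v,i)$ of this chain has index two. It
corresponds to the primitive $\xi_i^{2^{v+1-i}}$ of $B_*$, whose class
$h=h_{i,v+1-i}$ has internal degree $|h|=2^{v+1}-2^{v+1-i}$. The
two-dimensional module $B\otimes_{B'}\F$ gives an exact sequence
\begin{equation}
\label{step}
\Ext_B^{s-1,t-|h|}(V)\stackrel{h}{\lra}\Ext_B^{s,t}(V)\lra
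\Ext_{B'}^{s,t}(V).
\end{equation}
Suppose that $\Ext_{B'}^{s,t}(V)=0$ for $t<d(s-c')$. This holds with
$c'=0$ at the start of the chain.

If $|h|\ge d$, then \eqref{step} shows that a class of
$\Ext_B^{s,t}(V)$ with $t<d(s-c')$ is divisible by every power of $h$.
It is therefore zero, and $c'$ is unchanged.

The inequality $|h|<d$ holds only for $v=j$ and $i\le i_0$. For these
$i$ we have $j_0+1-i\ge i$, so there is an $e_0$, depending only on
$i_0$, such that $h_{i,j_0+1-i}^{e_0}=0$ in $\Ext_{B(j_0,i)}(\F)$.
Raising to the power $2^{j-j_0}$ defines a map of Hopf algebras
$B(j_0,i)_*\lra B(j,i)_*$, multiplying degrees by $2^{j-j_0}$. The
induced ring map on cohomology sends $h_{i,j_0+1-i}$ to $h$. Thus
$h^{e_0}=0$ for every $j\ge j_0$. By \eqref{step}, a class with
$t<d(s-c'-e_0)$ is divisible by $h^{e_0}$ and hence is zero.

So $\Ext_B^{s,t}(V)=0$ for $t<d(s-i_0e_0)$ and every $B$ in the chain.
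In a fixed bidegree $\Ext_\A(V)$ agrees with $\Ext_{\A(v)}(V)$ for large
$v$. The Lemma follows with $c=i_0e_0$.
\end{proof}

\subsection{The order of the connecting map}

Let $I$ be the fibre of the unit $\mathbb S\lra H\F$, and write $I^sM$
for $I^{\wedge s}\wedge M$. These spectra form the canonical Adams tower
of $M$, which is exact in $M$.

\begin{defn}
A spectrum $M$ is \emph{$(s,\ell)$-small} if the map
$\pi_0(I^{s'+\ell}M)\lra\pi_0(I^{s'}M)$ is zero for every $s'\ge s$.
\end{defn}

\begin{lemma}
\label{small}
\begin{enumerate}
\item[(i)] If $M$ is $(s,\ell)$-small, then $2^{s+\ell}\pi_0(M)=0$.
\item[(ii)] Let $M'\lra M\lra M''$ be a fibre sequence. If $M'$ is
$(s,\ell')$-small and $M''$ is $(s,\ell'')$-small, then $M$ is
$(s,\ell'+\ell'')$-small.
\item[(iii)] Let $M$ be bounded below with finite homotopy groups, and
suppose that $\Ext_\A^{s',s'+d}(H^*M)=0$ for all $s'>s$. Then
$\pi_d(I^{s'+1}M)\lra\pi_d(I^{s'}M)$ is zero for all $s'\ge s$.
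\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $2\in\pi_0(\mathbb S)$ lifts to $I$.

For (ii), take an element of $\pi_0(I^{s'+\ell'+\ell''}M)$. Its image in
$\pi_0(I^{s'+\ell'}M)$ maps to zero in $\pi_0(I^{s'+\ell'}M'')$, and so
comes from $\pi_0(I^{s'+\ell'}M')$. That group maps to zero in
$\pi_0(I^{s'}M')$.

For (iii), take $y\in\pi_d(I^{s'+1}M)$. Its Hurewicz image is a
$d_1$-cycle of filtration $s'+1$ in the Adams spectral sequence, hence
is $d_1z$ for some $z\in H_{d+1}(I^{s'}M)$. Subtract from $y$ the image
of $z$ under the connecting map. This does not change the image of $y$
in $\pi_d(I^{s'}M)$, and the result lifts to $I^{s'+2}M$. Repeating the
argument shows that the image of $y$ has infinite Adams filtration in
$I^{s'}M$. This spectrum is bounded below with finite homotopy groups,
so the image is zero.
\end{proof}

For small $j$ the line of Anderson and Davis is too steep for our
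purpose. We replace it by the line for $MU\wedge M_j$, at a sublinear
cost.

\begin{lemma}
\label{lowlayers}
For every $j\ge1$ the spectrum $M_j$ is $(k/2,f(2^jk))$-small.
\end{lemma}

\begin{proof}
The Adams $E_2$-term of $BP\wedge M_j$ is $\Ext_{\mathcal E}(H^*M_j)$,
where $\mathcal E$ is the exterior algebra on the Milnor primitives. By
Proposition~\ref{layers}~(i), $H^*M_j$ is free over the subalgebra
generated by the first $j$ of them. The others have degree at least
$2^{j+1}-1$. By change of rings, the $E_2$-term vanishes unless
\[
t-s\ge(2^{j+1}-2)s-(2^j-1)k.
\]
In particular it vanishes when $t-s\le0$ and $s>k/2$. Now $MU$ is a
wedge of nonnegative suspensions of $BP$. So Lemma~\ref{small}~(iii),
applied to $BP\wedge M_j$, shows that
\begin{equation}
\label{MUzero}
MU_d(I^{s'+1}M_j)\lra MU_d(I^{s'}M_j)\quad\text{is zero for }
d\le0,\ s'\ge k/2.
\end{equation}

Let $Y$ be the fibre of $\mathbb S\lra MU$. Each $MU\wedge Y^{\wedge u}$
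is a wedge of nonnegative suspensions of $MU$. By \eqref{MUzero}, for
$s'\ge k/2$ an element in the image of
\[
\pi_0(Y^{\wedge u}\wedge I^{s'+1}M_j)\lra
\pi_0(Y^{\wedge u}\wedge I^{s'}M_j)
\]
has trivial $MU$-Hurewicz image, and so lifts to
$Y^{\wedge(u+1)}\wedge I^{s'}M_j$. By induction, the image of
$\pi_0(I^{s'+\ell}M_j)$ in $\pi_0(I^{s'}M_j)$ has $MU$-Adams filtration
at least $\ell$. Since $I^{s'}M_j$ is $(-2^jk)$-connective, this image
is zero for $\ell=f(2^jk)$.
\end{proof}

\begin{thm}
\label{order}
There is a nondecreasing function $\delta(k)=o(k)$, independent of $m$
and $J$, such that $2^{k/2+J+\delta(k)}$ annihilates $\pi_0\T(W_{2^J})$.
\end{thm}

\begin{proof}
Fix $0<\epsilon<1/2$, take $j_0$ and $c$ from Lemma~\ref{line}, and put
\[
s=\Bigl\lceil\frac{k+2c}{2-2\epsilon}\Bigr\rceil\ge\frac k2.
\]
Let $j\ge j_0$ and $s'>s$. Since $2^j\epsilon\ge1$, we have
\[
(2-\epsilon)2^j(s'-c)-s'\ \ge\ 2^j\bigl((2-2\epsilon)s'-2c\bigr)\ >\ 2^jk.
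\]
By Proposition~\ref{layers}~(i), Lemma~\ref{line} applies to the
cohomology of $\Sigma^{2^jk}M_j$, and it gives
$\Ext_\A^{s',s'}(H^*M_j)=0$. Hence $M_j$ is $(s,1)$-small by
Lemma~\ref{small}~(iii). For $j<j_0$, the spectrum $M_j$ is
$(s,f(2^jk))$-small by Lemma~\ref{lowlayers}.

Applying parts (i) and (ii) of Lemma~\ref{small} to the sequences
\eqref{Ttower}, we find that $\pi_0\T(W_{2^J})$ is annihilated by
$2^{k/2+J+\delta_\epsilon(k)}$, where
\[
\delta_\epsilon(k)=s-\frac k2+\sum_{1\le j<j_0}f(2^jk).
\]
This nonnegative integer depends only on $k$ and $\epsilon$. As
$f(d)=o(d)$, the ratio $\delta_\epsilon(k)/k$ tends to
$1/(2-2\epsilon)-1/2$. Therefore $\min_\epsilon\delta_\epsilon(k)$ is
$o(k)$. Let $\delta(k)$ be the largest of the numbers
$\min_\epsilon\delta_\epsilon(k')$ for even $k'$ with $2\le k'\le k$,
and put $\delta(0)=\delta(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
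Put $r_0=qk$. By Theorem~\ref{order} and Proposition~\ref{layers}~(ii),
we have $2^a\cdot\Omega^{r_0}\nu=0$ in
$\pi_0\N(\Omega^{r_0}L,\Omega^{r_0}W_q)$.

By the convergence estimate for the identity functor, the cofibre of
\[
\Sigma^\infty\Omega^{r_0}L^{[N]}(U)\lra
\Sigma^\infty\Omega^{r_0}L_q^{[N]}(U)
\]
is $((q+1)N\dim U-c)$-connective for some $c$. Fact~(c) of
\S\ref{prelim} and induction over \eqref{tower} show that
\[
\N(\Omega^{r_0}L_q,\Omega^{r_0}W_q)\lra\N(\Omega^{r_0}L,\Omega^{r_0}W_q)
\]
is an equivalence. Hence $2^a\cdot\Omega^{r_0}\partial=0$ as well.
Setting $U=0$, we find that $2^a$ annihilates the second map in the
fibration sequence
\[
\Omega^{r_0+1}P_qS^m\lra\Omega^{r_0+k+1}P_qS^{m+k}
\xrightarrow{\ \Omega^{r_0}\partial\ }\Omega^{r_0}W_q(S^m).
\]
That map is a loop map, so its composite with the $2^a$-power map of the
middle space is null homotopic. The power map therefore lifts to the
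fibre. This is the Theorem for $r=r_0+1$, and larger values of $r$ follow
by looping.
\end{proof}

\section{Exponents and the $EHP$ spectral sequence}

\subsection{Desuspension of homotopy classes and exponent bounds}

The filtration which underlies the $EHP$ spectral sequence is by the
images of the maps $E^k$. To transfer Theorem~C to this filtration, $q$
must be large enough for $P_qS^m$ to have the right homotopy in the
given degree. It must also be small enough for that degree to survive
looping $qk+1$ times. Both conditions can be met when $k<m$.

\begin{proof}[Proof of Corollary D]
Let $q=2^J$ be the least power of $2$ with $u\le2q(m-1)$, where
$J\ge0$. On odd spheres $P_q$ agrees with $P_{2q-1}$. So for odd
$y\ge3$ the map $S^y\lra P_qS^y$ is $(2q(y-1)+1)$-connected, and
\[
\pi_u(S^m)\cong\pi_u(P_qS^m),\qquad
\pi_{u+k}(S^{m+k})\cong\pi_{u+k}(P_qS^{m+k}).
\]
If $q=1$, then $E^k$ is an isomorphism. Otherwise $u>q(m-1)\ge qk$, and
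Theorem~C applies with $r=u$. It shows that the cokernel is annihilated
by $2^{k/2+\delta(k)}q$, and $q<u/(m-1)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $\sigma=t-2n-1>0$, $n_0=n$ and $n_{i+1}=\lceil n_i/2\rceil$. When
$n_{i+1}<n_i$, Corollary~D applies with $m=2n_{i+1}+1$,
$k=2(n_i-n_{i+1})\le n$ and $u=m+\sigma\le t$. So in all cases the
cokernel of the suspension
\[
\pi_{2n_{i+1}+1+\sigma}(S^{2n_{i+1}+1})\lra
\pi_{2n_i+1+\sigma}(S^{2n_i+1})
\]
has exponent at most $2^{n_i-n_{i+1}+\delta(n)}t$. Use this for
$0\le i<b$, and then apply Selick's bound to $S^{2n_b+1}$. Since
$n_b\le2^{-b}n+1$, the exponent of $\pi_t(S^{2n+1})$ is at most
\[
2^{n-n_b+b\delta(n)}\,t^{\,b}\cdot2^{(3n_b+1)/2}\ \le\
2^{(1+2^{-b-1})n+b\delta(n)+1}\,t^{\,b}.
\]
This is the first assertion, with $\gamma_b(n)=b\delta(n)+1$. For the
second, choose $b$ with $2^{-b-1}\le\epsilon/3$ and put
$\eta=\epsilon/(3b)$.
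\end{proof}

In high degrees there are enough loops to desuspend to the circle in a
single step.

\begin{lemma}
\label{circle}
For $u\ge2$ and $J\ge0$ the map
$\pi_u(P_{2^{J+1}}S^1)\lra\pi_u(P_{2^J}S^1)$ is zero.
\end{lemma}

\begin{proof}
Suppose that some element has nonzero image, and let $j\le J$ be least
such that its image $y\in\pi_u(P_{2^j}S^1)$ is nonzero. Then $y$ comes
from a class $z$ in the homotopy of the $j$-th layer of the tower. Since
$y$ lifts to the next stage, $d^1z=0$. By the theorem of Behrens and
Kuhn, $z$ is a $d^1$-boundary. Hence $y=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume that $q=2^J$. If $t\le6qn$, the bound follows from
Theorem~A with $2^{-b-1}<\epsilon$, because $t^{\,b}\le(6n)^bq^b$.

Let $t>6qn$. Apply Theorem~C with $m=1$ and $k=2n$, with $2q$ in place
of $q$, and with $r=t-2n>4qn$. For $x\in\pi_t(S^{2n+1})$ and
$a=n+J+1+\delta(2n)$, the image of $2^ax$ in $\pi_t(P_{2q}S^{2n+1})$ is
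$E^{2n}y$ for some $y\in\pi_{t-2n}(P_{2q}S^1)$. By Lemma~\ref{circle},
$y$ maps to zero in $P_qS^1$. Hence $2^ax$ maps to zero in
$\pi_t(P_qS^{2n+1})$. Since $2^a=2^{n+\delta(2n)+1}q$ and
$\delta(2n)=o(n)$, the Theorem follows.
\end{proof}

\subsection{The limits of the method}

The dependence on $t$ and $q$ has a single source. In
Lemma~\ref{small}~(ii) every layer of the tower costs one further power
of $2$, and this produces the summand $J$ in Theorem~\ref{order}.
Vanishing lines for the layers cannot by themselves remove this cost, as
they give no information about the maps by which the layers are
attached.

Suppose that for one even $k$ there were an $a$ such that $2^a\nu=0$ in
$\pi_0\T(W_q)$ for all odd $m$ and all $q$. The proofs of Theorem~C and
Corollary~D would then show that $2^a$ annihilates the cokernel of $E^k$
in all degrees when $m>k$. This would bound the exponent of $S^{2n+1}$
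by $2^{2an/k+O(1)}$. We do not know whether it can happen with $a<3k/4$.

\end{document}
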